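\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}

\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frh}{{\mathfrak h}}
\newcommand{\frl}{{\mathfrak l}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\fru}{{\mathfrak u}}
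\newcommand{\frX}{{\mathfrak X}}
\newcommand{\tU}{\widetilde U}
\newcommand{\RG}{R\Gamma}
\newcommand{\RHom}{R{\rm Hom}}
\newcommand{\Fib}{{\rm Fib}}
\newcommand{\Loc}{{\rm Loc}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\Fl}{{\rm Fl}}
\newcommand{\la}{{\rm la}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Proof}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill $\Box$ \medskip}

\begin{document}

\begin{center}\Large
{\bf Non-vanishing of the $p$-adic Jacquet--Langlands functor for $GL_n$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small {\bf Abstract.} Let $F$ be a finite extension of $\Qp$ and $D$ the
central division algebra over $F$ of invariant $1/n$. Using the $p$-adic
cohomology of the Lubin--Tate tower, Scholze has attached to an admissible
unitary Banach representation $\Pi$ of $GL_n(F)$ admissible representations
$S^i(\Pi)$ of $D^\times$. We show by local means, for all $n$ and $F$, that
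they are not all zero if $\Pi \neq 0$ has a regular infinitesimal character.
If the entries of this character are pairwise incongruent modulo $\bbZ$,
then only the middle degree $n-1$ contributes, and $S^{n-1}$ is exact and
faithful. It follows that Scholze's functor is non-zero on every mod $p$
principal series representation. The main ingredient is that the
localization of a non-zero locally analytic representation can never be
supported on the boundary of Drinfeld's space.}

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Qp$, let $n \ge 2$, and let $D$ be the
central division algebra over $F$ of invariant $1/n$. The deformations of a
one-dimensional formal $\cO_F$-module of height $n$, taken with level
structures, form the Lubin--Tate tower. The groups $G = GL_n(F)$ and
$G' = D^\times$ act on it, and for $\ell \neq p$ its $\ell$-adic cohomology
contains the Jacquet--Langlands correspondence. For representations on
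$p$-adic Banach spaces no such correspondence is given in advance. Instead
one uses the tower to {\it define} functors $S^i$ from admissible
representations of $G$ to admissible representations of $G'$. We are
concerned with two basic questions about these functors: are they non-zero
on a given representation, and in which degrees?\\

{\it Historical overview.} For $\ell$-adic coefficients both questions were
treated by local methods by M. Strauch \cite{St}. He showed with a Lefschetz
formula that a supercuspidal representation contributes $n$ times its
Jacquet--Langlands transfer to the Euler--Poincar\'e characteristic. By
studying the boundary of the deformation spaces he also showed, under a
finiteness hypothesis, that it contributes only in degree $n-1$. Y. Mieda
\cite{Mi} proved the latter statement without the hypothesis, and the
Lefschetz argument was extended to local shtukas in \cite{HKW}.

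The functors $S^i$ are due to P. Scholze \cite{Sch2}, who proved that they
preserve admissibility. No character formula is available for them, and
their non-vanishing has been studied mostly for $GL_2(\Qp)$. There it is
known in many cases by global methods, through work of V. Pa\v{s}k\=unas
\cite{Pas} and of Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS}; see
\cite{LSW} for a computation in the de Rham case. D. Hansen and L. Mann
\cite{HM} proved a duality theorem and bounds for Gelfand--Kirillov
dimensions. They state the non-vanishing on mod $p$ principal series of
$GL_2(F)$ as a conjecture. Vanishing in high degrees has been obtained for
certain induced representations from the perfectoidness of quotients of the
tower \cite{Lu}, \cite{JL}, \cite{Yi}. For upper bounds on the cohomological
amplitude with locally analytic coefficients see \cite{Xi}, and for
vanishing theorems in the setting of Shimura varieties see \cite{LP}.
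Finally, G. Dospinescu and J. E. Rodr\'iguez Camargo \cite{DRC}, extending
work of L. Pan \cite{Pan} for $n=2$, proved that $G$ and $G'$ have the same
locally analytic functions on the tower. They deduced that $S^i$ commutes
with the passage to locally analytic vectors and preserves infinitesimal
characters. The present paper rests on their results.\\

{\it The present approach.} We prove $p$-adic counterparts of both results
of \cite{St}, for all $n$ and $F$, and without global arguments. Let
$\Pi \neq 0$ be an admissible unitary Banach representation of $G$ whose
locally analytic vectors have infinitesimal character
$(\lambda_1,\ldots,\lambda_n)$ at one embedding of $F$. If the $\lambda_i$
are distinct, then some $S^i(\Pi)$ is non-zero. If they are distinct modulo
$\bbZ$, then $S^i(\Pi)$ is non-zero exactly for $i = n-1$. The precise
statement, whose first part does not require the existence of an
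infinitesimal character, is Theorem \ref{main}. Corollary \ref{modp} draws
consequences modulo $p$; its case $n=2$ contains the conjecture of Hansen
and Mann just mentioned.

Two cases remain outside our results. We do not prove non-vanishing for
Banach representations whose infinitesimal character is singular at every
embedding of $F$, nor for mod $p$ representations which have no suitable
lift to characteristic zero.\\

{\it Summary of content.} In section 2 we state the main theorem. We then
express the locally analytic vectors of $S^i(\Pi)$ as the cohomology of a
complex $\cG$ of twisted $\cD$-modules on the Gross--Hopkins period space.
On the tower, $\cG$ becomes the complex which computes the cohomology of
$\pi = \Pi^\la$ with respect to the nilpotent Lie algebra attached to a
variable point of Drinfeld's space $\Omega \subset \bbP^{n-1}$.

Section 3 contains the main new argument. If this Lie algebra cohomology
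vanishes on $\Omega$, then $\pi = 0$. The reason is that the complement of
$\Omega$ meets every line through a point of $\Omega$ in a profinite set. The
result is an analytic relative of Casselman's submodule theorem in the form
given by Beilinson and Bernstein \cite{BB2}, and as in their proof we proceed
one simple root at a time.

In section 4 we show that $\cG$ vanishes if its cohomology does, provided
that the infinitesimal character is regular. This combines the translation
argument of \cite{BB1} with Beilinson's resolution of the diagonal
\cite{Bei}, and it yields the non-vanishing. The concentration in the middle
degree follows from Serre duality and the exactness of localization, used
once for each of the two groups. The appendix collects the auxiliary
results. The proof of exactness given there follows the method of Ardakov and
Wadsley \cite{AW}, applied to blow-ups as in \cite{HPSS}.\\

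{\bf Notation.} $C$ is the completion of an algebraic closure of $F$.
Representations have coefficients in a finite extension $L \subset C$ of $F$
which splits $D$, and which may be enlarged at will. Except in section 3,
topological vector spaces are regarded as solid vector spaces, and $\otimes$
is the solid tensor product, taken over $L$ unless otherwise indicated. It
commutes with colimits. For Banach spaces it is the completed tensor product,
and Banach spaces are flat \cite{RR1}. The Chevalley--Eilenberg cochain and
chain complexes of a Lie algebra ${\mathfrak a}$ with coefficients in $E$ are
written $C^\bullet({\mathfrak a},E)$ and $C_\bullet({\mathfrak a},E)$. The
mapping fibre of a morphism of complexes is written $\Fib$.

\section{The Lubin--Tate tower with $p$-adic coefficients}

\subsection{The period morphisms}

\begin{para}\label{periods}
Let $\cM$ be the Lubin--Tate space at infinite level over $C$. It carries
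commuting actions of $G$ and $G'$ and two equivariant period morphisms
(\cite{HG}, \cite{SW}, \cite[Introduction]{DRC})
$$\pi_{\rm GH}: \cM \lra P' \,, \qquad
\pi_{\rm HT}: \cM \lra \Omega \subset P \,.$$
Here $P$ and $P'$ are projective spaces of dimension $n-1$, with actions of
$G$ and $G'$ respectively, and $\Omega$ is the complement of the $F$-rational
hyperplanes. The first map is a pro-\'etale $G$-torsor. The second is a
pro-\'etale $G'$-torsor, which has a reduction to $\cO_D^\times$.

A {\it toric chart} on a smooth affinoid $V$ over $C$ is a map to the
$(n-1)$-dimensional torus $\{|T_i|=1\}$ which is a composite of rational
embeddings and finite \'etale maps. Extracting $p$-power roots of the $T_i$
gives an affinoid perfectoid torsor $V_\infty \to V$ under
$\Gamma = \bbZ_p(1)^{n-1}$. Every rational subdomain of a polydisc has a
toric chart.

We call a rational affinoid $U \subset P'$ {\it small} if it has a toric
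chart and if $\pi_{\rm GH}$ has a reduction $\tU \subset \cM$ over $U$ to a
compact open subgroup $K \subset G$. Small affinoids form a basis of the
topology, stable under intersections. For such $U$ we put
$$\tU_\infty = \tU \times_U U_\infty \,, \qquad R = \hO(\tU_\infty) \,.$$
Thus $\tU_\infty \to U$ is an affinoid perfectoid $K \times \Gamma$-torsor.
\end{para}

\begin{para}\label{centre}
The Lie algebras $\frg = M_n(F) \otimes_F L$ and $\frg' = D \otimes_F L$ are
direct factors of $\Lie(G) \otimes_{\Qp} L$ and $\Lie(G') \otimes_{\Qp} L$.
We identify both with $\mathfrak{gl}_n$ in such a way that $P$ and $P'$ are
the spaces of lines in the standard representation. The centres of their
enveloping algebras become
$$Z = L[\lambda_1,\ldots,\lambda_n]^{{\mathfrak S}_n} \,, \qquad
\mbox{and we put} \quad
\delta = \prod_{i \neq j}(\lambda_i - \lambda_j) \in Z \,.$$
A character $\lambda$ of $Z$ is {\it regular} if $\delta(\lambda) \neq 0$,
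and {\it generic} if $\lambda_i - \lambda_j \notin \bbZ$ for all $i \neq j$.
A module {\it has generalized infinitesimal character} $\lambda$ if it is
killed by a power of $\ker(\lambda)$. The involution
$\lambda \mapsto -\lambda$ preserves $\delta$, regularity and genericity. We
therefore do not keep track of it when we pass to duals or from one group to
the other.
\end{para}

\begin{para}\label{Dmodules}
The following applies equally to $(P,\frg)$ and, with primes, to
$(P',\frg')$. Let $\frn \subset \frp \subset \cO_P \otimes \frg$ be the
subbundles whose fibres at a point are the nilradical of its stabilizer and
the stabilizer itself. The bundle $\frn$ is abelian and isomorphic to the
cotangent bundle. Hence $\omega = \Lambda^{n-1}\frn$ is the canonical bundle,
and $\RG(P,\Lambda^k\frn)$ is one-dimensional and sits in degree $k$.

By a {\it $\cD$-module} we mean an $\cO_P$-module $\cE$ with a compatible
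action of $\frg$ on which $\frn$ acts by zero. The bundle $\frp/\frn$, which
is locally $\cO_P \otimes \frl$ with
$\frl = \mathfrak{gl}_1 \times \mathfrak{gl}_{n-1}$, then acts linearly. So
the centre
$$Z(\frl) = L[\mu_1,\ldots,\mu_n]^{{\mathfrak S}_{n-1}}$$
acts on $\cE$ by endomorphisms of $\cD$-modules. Here ${\mathfrak S}_{n-1}$
fixes $\mu_1$, and the coordinates are shifted so that $Z$ acts through the
inclusion of the symmetric polynomials. In the tautological sequence
$$0 \lra \cO(-1) \lra \cO^n \lra Q \lra 0$$
the bundle $\cO(-1)$ has weight $e_1$ and $Q$ has weights $e_2,\ldots,e_n$.

Let $\cW$ be the homogeneous bundle attached to a representation of the Levi
subgroup. Then $\cE \otimes \cW$ is again a $\cD$-module. It is also a module
over $Z(\frl) \otimes Z$, where the first factor acts on $\cE$ and the second
acts diagonally. By Kostant's theorem (\cite{Ko}, \cite[Thm. 2.5]{BG}) for
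$\frl$ it is killed by the elements
\begin{equation}\label{kostant}
\prod_\nu \bigl(1 \otimes z - z(\mu+\nu) \otimes 1\bigr) \,, \qquad z \in Z \,,
\end{equation}
where $\nu$ runs through the weights of $\cW$. Their common zeros are the
pairs $(\mu,\lambda)$ for which $\lambda$ is a permutation of some $\mu+\nu$.
\end{para}

\subsection{$p$-adic cohomology and statement of the main result}

\begin{para}\label{scholze}
Let $\Pi$ be an admissible unitary Banach representation of $G$, with
$G$-stable unit ball $\Pi^\circ$. Descent along $\pi_{\rm GH}$ gives sheaves
$\cF_{\Pi^\circ/p^k}$ and $\cF_\Pi$ on $P'$. Put
$$S(\Pi) = \RG(P',\cF_\Pi) =
\Bigl(R\varprojlim_k \RG(P',\cF_{\Pi^\circ/p^k})\Bigr)[1/p] \,.$$
Scholze's finiteness and primitive comparison theorems \cite{Sch2} give the
following after passage to the limit (cf. \cite[\S 3.3]{Pas}, \cite{DRC}).
The cohomology groups $S^i(\Pi)$ are admissible unitary Banach
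representations of $G'$, they vanish for $i > 2n-2$, and
\begin{equation}\label{primitive}
S(\Pi) \otimes C \simeq \RG(P',\cF_\Pi \otimes \hO) \,.
\end{equation}
We write $\pi = \Pi^\la$ for the locally analytic vectors. They are dense in
$\Pi$ and form an admissible locally analytic representation \cite{ST}.
\end{para}

\begin{thm}\label{main}
Let $\Pi$ be an admissible unitary Banach representation of $GL_n(F)$.

(i) If $S^i(\Pi) = 0$ for all $i$, then $\delta$ acts locally nilpotently on
$\pi$. In particular, some $S^i(\Pi)$ is non-zero as soon as $\pi$ contains a
non-zero vector on which $Z$ acts by a regular character.

(ii) Suppose that $\pi$ has a generic generalized infinitesimal character.
Then $S^i(\Pi) = 0$ for $i \neq n-1$, and $S^{n-1}(\Pi)$ is
infinite-dimensional unless $\Pi = 0$.

(iii) On the category of those $\Pi$ for which $\pi$ has a given generic
generalized infinitesimal character, $S^{n-1}$ is exact and faithful.
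\end{thm}

{\it Remark.} The hypotheses concern only the factor of
$\Lie(G) \otimes_{\Qp} L$ which belongs to the inclusion $F \subset L$. The
functors $S^i$ do not depend on the embedding of $L$ into $C$. Changing that
embedding, we see that the theorem holds for each embedding of $F$ into the
coefficient field.

\subsection{Locally analytic functions on the tower}

\begin{para}\label{lafacts}
We recall some properties of derived locally analytic vectors $E^{R\la}$ for
a compact $p$-adic Lie group $H$ (\cite{RR1}, \cite{RR2}; see the summary in
\cite[\S 2.1]{RC}). One has $\RG(H,E) = \RG(H,E^{R\la})$. If $E'$ is locally
analytic, then $(E \otimes E')^{R\la} = E^{R\la} \otimes E'$ and
$H^i(H,E') = H^i(\Lie H,E')^H$. For an admissible Banach representation,
$E^{R\la} = E^\la$. The functor $\RG(H,-)$ commutes with filtered colimits
and with tensoring by a space with trivial action.
\end{para}

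\begin{thm}[Dospinescu--Rodr\'iguez Camargo]\label{drc}
Let $U$ be small and let $K' \subset G'$ be a compact open subgroup which
stabilizes $\tU$.

(i) The derived locally analytic vectors of $\RG(\tU,\hO)$ for $K$, for $K'$
and for $K \times K'$ coincide. They form an algebra $\cO^\la(\tU)$ in degree
zero.

(ii) Both $\frn$ and $\frn'$ act by zero on $\cO^\la(\tU)$, and the resulting
actions of the Levi quotients are identified. In particular, the two actions
of $Z$ on $\cO^\la(\tU)$ agree, up to the involution
$\lambda \mapsto -\lambda$.

(iii) The geometric Sen operator of $\tU \to U$ is an isomorphism of
$\Lie(\Gamma) \otimes_{\Qp} R$ onto the pull-back of $\frn$ to $R$.
\end{thm}

Part (i) is \cite[Thm. 1.5 and Cor. 1.2]{DRC}, the latter being reduced
modulo the kernel of the map from the period sheaf to $\hO$. Part (ii) is
\cite[Thm. 1.6]{DRC}, in the form which gives Cor. 1.3 there. Part (iii) is
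\cite[Thm. 1.4]{DRC}.

\begin{para}\label{sen}
We also use the local decompletion theorem of geometric Sen theory
(\cite[Thms. 1.0.4 and 1.0.7]{RC}, proved for general charts in \S\S 2--3
there). Let $E$ be a locally analytic Banach representation of $K$. Let
$R^{\rm sm} \subset R$ be the union of the rings of functions on the finite
layers of $\tU_\infty \to U$. Let $E^{\rm Sen} \subset E \otimes R$ consist
of the vectors which are smooth for $K$ and locally analytic for $\Gamma$.

Then $E^{\rm Sen}$ arises by extension of scalars from an orthonormalizable
Banach module over one of the finite layers, and its formation commutes with
rational localization on $U$. One has
$E^{\rm Sen} \otimes_{R^{\rm sm}} R = E \otimes R$ and
$$\varinjlim_\Delta \RG(\Delta, E \otimes R) \simeq
C^\bullet(\Lie\,\Gamma, E^{\rm Sen}) \,,$$
where $\Delta$ runs through the open normal subgroups of $K \times \Gamma$.
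The $R$-linear extension of the action of $\Lie\,\Gamma$ to $E \otimes R$ is
given by the geometric Sen operator. All of this is functorial in $E$.
\end{para}

\subsection{A complex on the period space}

\begin{para}
For a small affinoid $U$ let $\cG(U)$ be the complex of continuous cochains
of $G$ with values in the sections of $\pi \otimes \cO^\la$ over
$\pi_{\rm GH}^{-1}(U)$. This preimage is a disjoint union of translates of
$\tU$, so Shapiro's lemma gives
$$\cG(U) \simeq \RG(K, \pi \otimes \cO^\la(\tU)) \,.$$
The actions of $\cO(U)$ and $\frg'$ commute with $G$. By \ref{drc} (ii) they
make $U \mapsto \cG(U)$ a complex of presheaves of $\cD$-modules on $P'$. We
use the notion of a quasi-coherent complex, and of its cohomology, from
\ref{qc}.
\end{para}

\begin{prop}\label{G}
(i) The complex $\cG$ is quasi-coherent. For small $U$ there is a
quasi-isomorphism, compatible with the action of $Z$ on $\pi$,
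$$\cG(U) \otimes^{\bf L}_{\cO(U)} R \simeq C^\bullet(\frn, \pi \otimes R) \,.$$

(ii) One has $H^i(P',\cG) \simeq S^i(\Pi)^\la \otimes C$ as $\frg'$-modules.

(iii) On the cohomology of $\cG(U)$, the action of $Z$ through $\frg'$ agrees
with its action through $\pi$.
\end{prop}

\Proof (i) By \ref{lafacts} and \ref{drc} (i) we have
$$\cG(U) \simeq \RG(K,\pi \otimes \RG(\tU,\hO))
\simeq \RG(K \times \Gamma, \pi \otimes R) \,.$$
Write $\pi = \varinjlim \pi_m$, where $\pi_m$ is the Banach space of analytic
vectors for a shrinking sequence of good open normal subgroups of $K$. Each
$\pi_m$ is stable under $K$ and $\frg$. Galois descent along the finite
layers and \ref{sen} give
$$\cG(U) \otimes_{\cO(U)} R^{\rm sm} \simeq
\varinjlim_m C^\bullet(\Lie\,\Gamma, \pi_m^{\rm Sen}) \,.$$
The right side commutes with rational localization, and $R^{\rm sm}$ is a
union of faithfully flat finite \'etale $\cO(U)$-algebras. So $\cG$ is
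quasi-coherent. Extending scalars to $R$ and using \ref{drc} (iii) gives the
formula.

(ii) Fix a finite covering of $P'$ by small affinoids and a group $K'$ which
stabilizes all their reductions $\tU$. For $U$ an intersection of members of
the covering, consider the natural $K'$-equivariant map
$$\cG(U) \lra \RG(U,\cF_\Pi \otimes \hO) = \RG(K, \Pi \otimes \RG(\tU,\hO)) \,.$$
By \ref{lafacts} and \ref{drc} (i), the derived $K'$-locally analytic vectors
of the target are $\RG(K,\Pi \otimes \cO^\la(\tU))$. Since $\cO^\la(\tU)$ is
locally analytic for $K$, we may replace $\Pi$ by $\pi$ here, and we obtain
$\cG(U)$. Passing to \v{C}ech complexes and using (\ref{primitive}), we find
$\RG(P',\cG) \simeq (S(\Pi) \otimes C)^{R\la}$. The assertion follows because
the $S^i(\Pi)$ are admissible.

(iii) The cohomology of $\cG(U)$ consists of the $K$-invariants in the Lie
algebra cohomology of $\pi \otimes \cO^\la(\tU)$. By Wigner's lemma, the
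action of $Z$ on the first factor agrees there with its action on the second,
composed with the antipode. Now apply \ref{drc} (ii). \eop

\section{The boundary of Drinfeld's space}

\subsection{Families of projective lines}

\begin{para}\label{indbanach}
In this section all spaces are Berkovich spaces over $C$, and acyclicity
refers to complexes of abstract vector spaces. Let $E = \varinjlim E_m$ be
the colimit of a sequence of Banach spaces over $C$ on which $\frg$ acts by
bounded operators. The transition maps are continuous and equivariant, but
need not be injective. For an affinoid $S$ put
$$E(S) = \varinjlim_m E_m \widehat\otimes_C \cO(S) \,.$$
These groups define a sheaf ${\bf E}$ on every smooth space. Its stalk at a
point is the colimit of the $E(S)$ over the affinoid neighbourhoods of the
point. Each point has a countable basis of such neighbourhoods, because $C$
has a countable dense subfield.

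Let $T$ be a smooth projective variety, $\cW$ a vector bundle on $T$, and
$T_s$ the fibre of $T \times S \to S$ over a point $s$. Tate's acyclicity
theorem and base change for proper maps of topological spaces give
\begin{equation}\label{fibrecoh}
\RG(T_s, {\bf E} \otimes \cW) = {\bf E}_s \otimes_C \RG(T,\cW) \,.
\end{equation}
\end{para}

\begin{para}\label{setupline}
Fix a smooth affinoid $S$ and a point $s \in S$. Let $X$ be a bounded complex
whose terms are finite direct sums of copies of $E(S)$, and let
$\mathfrak{sl}_2 = \langle e,h,f \rangle$ act on $X$. We assume that the
differential and the action are given by matrices with entries in
$\cO(S) \otimes U(\frg)$. Then $X$ defines a complex $X_s$ of stalks at $s$,
and a complex of sheaves ${\bf X}$ on $\bbP^1 \times S$. The element
$$e(z) = \exp(z \, {\rm ad} f)(e) = e - zh - z^2 f$$
spans the nilradical of the Borel subalgebra attached to $z \in \bbP^1$. It is
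an invariant section of $\mathfrak{sl}_2 \otimes \cO(2)$. Put
$$\cN = \Fib\bigl(e(z): {\bf X} \lra {\bf X}(2)\bigr) \,.$$
Being a map of equivariant sheaves, $e(z)$ commutes with the diagonal action
of $-f$. We denote this endomorphism of $\cN$ by $\nabla$. On the affine line
it is given by $\nabla = \partial_z - f$.
\end{para}

\begin{lemma}\label{stalk}
Let $c \in \cO(S)$, and let $b$ be the point over $s$ of the section $z=c$.
Put $Y = \Fib(e(c): X_s \to X_s)$.

(i) The complex $\Fib(\nabla: \cN_b \to \cN_b)$ is quasi-isomorphic to $Y$.

(ii) The stalk $\cN_b$ is acyclic if and only if $Y$ is.
\end{lemma}

\Proof Put $t = z-c$. The sets $\{|t| \le r\} \times S'$, with $S'$ an
affinoid neighbourhood of $s$, form a basis of neighbourhoods of $b$. Write
$Y = \varinjlim Y_j$ as the colimit of a sequence of complexes of Banach
spaces, by letting $m$ grow and $S'$ shrink. For fixed $m$ the operator $f$ is
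bounded, so $u = \exp(tf)$ converges for small $r$. Thus $u$ is an
automorphism of ${\bf X}_b$, and
$$u^{-1} e(z) u = e(c) \,, \qquad u^{-1} \nabla u = \partial_t \,.$$
It identifies $\cN_b$ with the colimit over $j$ of the complexes of power
series $\sum y_k t^k$, $y_k \in Y_j$, of positive radius of convergence. On
these series $\partial_t$ is surjective and its kernel consists of the
constants. This proves (i). Moreover $Y$ is a direct summand of $\cN_b$,
which proves one implication in (ii).

Suppose that $Y$ is acyclic. A cocycle in $\cN_b$ is represented by a series
whose coefficients lie in the Banach space $B$ of cocycles of some $Y_j$. For
$j' \ge j$ consider the Banach space
$$B_{j'} = \{(y,x) \in B \times Y_{j'} \;|\; dx = y \mbox{ in } Y_{j'}\} \,.$$
The images of the $B_{j'}$ in $B$ exhaust $B$. By Baire's theorem and the open
mapping theorem, one of the maps $B_{j'} \to B$ is surjective and open. So
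$y_k = dx_k$ with $x_k \in Y_{j'}$ and $\|x_k\| \le \kappa \|y_k\|$ for a
constant $\kappa$. Our cocycle is the coboundary of $\sum x_k t^k$. \eop

\begin{prop}\label{line}
Let $\Sigma$ be a compact set of $\cH(s)$-rational points of the fibre
$\bbP^1_s$, where $\cH(s)$ is the completed residue field. Assume that each
point of $\Sigma$ lies on a section of $\bbP^1 \times S \to S$ defined near
$s$. If $\cN$ is acyclic at all points of $\bbP^1_s - \Sigma$, then it is
acyclic at all points of $\bbP^1_s$.
\end{prop}

\Proof The set $\Sigma$ is compact and ultrametric, hence profinite. It does
not contain $\bbP^1(C)$, because the residue field of $C$ is infinite. After a
constant change of coordinate we may assume that $\infty \notin \Sigma$. The
nilradical at $\infty$ is spanned by $f$. So \ref{stalk} (ii), applied in the
coordinate $1/z$, shows that $f$ is a quasi-isomorphism of $X_s$.

By (\ref{fibrecoh}) the cohomology of ${\bf X}$ and ${\bf X}(2)$ on $\bbP^1_s$
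is computed by $X_s$ and by $X_s \oplus X_s z \oplus X_s z^2$. On both,
$\nabla = \partial_z - f$ is a quasi-isomorphism, since $\partial_z$ is
nilpotent there and commutes with $f$. Hence the complex
$\mathcal K = \Fib(\nabla: \cN \to \cN)$ satisfies
$\RG(\bbP^1_s,\mathcal K) = 0$.

The cohomology sheaves of $\mathcal K$ on $\bbP^1_s$ are supported on
$\Sigma$. A sheaf on a profinite set has no higher cohomology, and it is zero
if it has no non-zero global section. Therefore $\mathcal K_b$ is acyclic for
every $b \in \Sigma$. By \ref{stalk} (i) and (ii), so is $\cN_b$. \eop

\subsection{Consequences for the flag variety}

\begin{thm}\label{boundary}
Let $E$ be as in \ref{indbanach}. Suppose that every point of $\Omega$ has an
affinoid neighbourhood $V$ such that $C^\bullet(\frn,E(S))$ is acyclic for all
affinoids $S$ over $V$. Then $E = 0$.
\end{thm}

\Proof Let $\Fl$ be the variety of full flags
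$W_1 \subset \ldots \subset W_n$ in the standard representation. Let
$\tilde\frn \subset \cO_\Fl \otimes \frg$ be the bundle of nilradicals of
Borel subalgebras, and put $\cN = C^\bullet(\tilde\frn,{\bf E})$. Denote by
$\Fl_d \subset \Fl$ the set of flags for which $W_d$ lies in no $F$-rational
hyperplane. Then
$$\Fl_1 \subset \Fl_2 \subset \ldots \subset \Fl_n = \Fl \,,$$
and $\Fl_1$ is the preimage of $\Omega$. We show by induction on $d$ that
$\cN$ is acyclic at all points of $\Fl_d$. The pull-back of $\frn$ is an ideal
in $\tilde\frn$. So the case $d = 1$ follows from the hypothesis and the
Hochschild--Serre spectral sequence.

Assume the claim for some $d<n$. Let $q$ be the $\bbP^1$-fibration of $\Fl$
which forgets $W_d$. The set $\Fl_{d+1}$ is a union of fibres of $q$; let
$q^{-1}(s)$ be one of them. On an affinoid neighbourhood $S$ of $s$ choose a
basis $v_1,\ldots,v_n$ of $\cO(S)^n$ adapted to the universal partial flag.
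The plane spanned by $v_d$ and $v_{d+1}$ gives an identification
$q^{-1}(S) = \bbP^1 \times S$ and a copy of $\mathfrak{sl}_2$ in
$\cO(S) \otimes \frg$. This copy normalizes the nilradical $\fru$ of the
stabilizer of the partial flag. The Lie algebra $\tilde\frn$ is the
semidirect product of $\fru$ and the line spanned by $e(z)$. Hence on
$q^{-1}(S)$ our complex $\cN$ is the complex of \ref{setupline} attached to
$X = C^\bullet(\fru,E(S))$.

Let $\Sigma = q^{-1}(s) - \Fl_d$. A flag in $\Sigma$ has $W_d \subset H$ for
some rational hyperplane $H$. This hyperplane contains $W_{d-1}(s)$, and it
does not contain $W_{d+1}(s)$. Hence $W_d = H \cap W_{d+1}(s)$. So $\Sigma$ is
the image of the compact set of rational hyperplanes containing $W_{d-1}(s)$
under the continuous map
$$H \longmapsto H \cap W_{d+1}(s) \in \bbP^1(\cH(s)) \,.$$
If $l$ is an equation of $H$, then $l(v_d)$ and $l(v_{d+1})$ do not both
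vanish at $s$. The kernel of $l$ on the plane spanned by $v_d$ and $v_{d+1}$
is then a section near $s$ through the point attached to $H$. Proposition
\ref{line} shows that $\cN$ is acyclic on all of $q^{-1}(s)$. This completes
the induction.

Thus $\cN$ is acyclic on $\Fl$. So is $C_\bullet(\tilde\frn,{\bf E})$, which
differs from $\cN$ by a shift and a line bundle. Its term in degree $-k$ is
${\bf E} \otimes \Lambda^k\tilde\frn$, and $\Lambda^k\tilde\frn$ is the bundle
of $k$-forms on $\Fl$, which has cohomology only in degree $k$. By
(\ref{fibrecoh}) the hypercohomology spectral sequence is concentrated in
total degree zero. Its term $E \otimes H^0(\Fl,\cO) = E$ must therefore
vanish. \eop

\section{The Jacquet--Langlands functor and its degrees}

\subsection{Non-vanishing}

\begin{prop}\label{translation}
Let $\cE$ be a quasi-coherent complex of $\cD$-modules on $P'$ with
$\RG(P',\cE) = 0$. Then $\cE[1/\delta] = 0$.
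\end{prop}

\Proof The endomorphism $\delta$ of $\cE$ is $\cO$-linear. By Lemma
\ref{beilinson} it suffices to show that a power of it kills each of the
groups
$$H = H^i(P', \cE \otimes \Lambda^k Q^\vee) \,, \qquad 0 \le k \le n-1 \,.$$
For $k=0$ these vanish. For $k>0$ we use the equivariant exact sequence
$$0 \lra \Lambda^k Q^\vee \lra \Lambda^k (\cO^n)^\vee \lra
(\Lambda^{k-1}Q^\vee)(1) \lra 0 \,.$$
The middle term is a trivial bundle, so its tensor product with $\cE$ has no
cohomology. The connecting map is then an isomorphism of
$Z(\frl) \otimes Z$-modules
$$H^{i-1}\bigl(P', \cE \otimes (\Lambda^{k-1}Q^\vee)(1)\bigr) \simeq H \,.$$

For $I \subset \{1,\ldots,n\}$ put $e_I = \sum_{j \in I} e_j$. The weights of
$\Lambda^kQ^\vee$ are the $-e_I$ with $|I| = k$ and $1 \notin I$. The weights
of $(\Lambda^{k-1}Q^\vee)(1)$ are the $-e_J$ with $|J| = k$ and $1 \in J$. Let
$(\mu,\lambda)$ be a zero of the annihilator of $H$. By (\ref{kostant}),
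$\lambda$ is a permutation of some $\mu - e_I$ and also of some $\mu - e_J$.
In the group ring of the additive group of $C$, with basis $(t^a)_{a \in C}$,
this means
$$(t^{-1}-1)\sum_{j \in I} t^{\mu_j} = (t^{-1}-1)\sum_{j \in J} t^{\mu_j} \,.$$
This ring is a domain, so the two sums are equal. Hence $\mu_1 = \mu_j$ for
some $j \in I$, and $\delta(\mu) = 0$. By the Nullstellensatz a power of
$\delta \otimes 1$ kills $H$. \eop

\noindent{\it Proof of Theorem \ref{main} (i).} Suppose that $S(\Pi) = 0$. By
\ref{G} (ii) and \ref{translation} we have $\cG[1/\delta] = 0$. By \ref{G}
(iii) we may let $\delta$ act through $\pi$ here. For a Banach algebra $B$
with a map from its spectrum to $\Omega$ put
$$N(B) = C^\bullet(\frn, \pi[1/\delta] \otimes B) \,.$$
The formation of $N(B)$ commutes with derived extension of scalars, because
$\pi[1/\delta]$ is flat over $L$. By \ref{G} (i), $N(B)$ is acyclic for
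$B = R$, and hence for every Banach $R$-algebra $B$. This holds for each small
$U$ and each choice of $\tU$.

Let $V \subset \Omega$ be a rational subdomain of a polydisc. Let $Y$ be the
pull-back to $V_\infty$ of an $\cO_D^\times$-reduction of $\pi_{\rm HT}$. It
is an affinoid perfectoid space over $\cM$. Cover it by finitely many rational
subsets, each of which maps into some $\tU$. Let $Y'$ be one of these subsets
or an intersection of several of them. Then $Y' \times_U U_\infty$ maps to
$\tU_\infty$, so $N$ is acyclic on its ring of functions. By Lemma
\ref{towers}, $N(\hO(Y'))$ is a direct summand of that complex, and is acyclic
too. Tate's acyclicity theorem on $Y$ shows that $N(\hO(Y))$ is acyclic. A
second application of \ref{towers} shows that $N(\cO(V))$ is acyclic.

Hence $N(\cO(S))$ is acyclic for every affinoid $S$ over $V$. The module
$E = \pi[1/\delta] \otimes C$ is the colimit of the Banach modules
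$\pi_m \otimes C$ along multiplication by $\delta$, and it satisfies the
hypothesis of Theorem \ref{boundary}. So $\pi[1/\delta] = 0$. \eop

\subsection{Vanishing outside the middle degree}

\begin{para}\label{setupmiddle}
Assume now that $\pi$ has a generic generalized infinitesimal character, and
let $M$ be the dual of $\pi$. Fix a finite covering of $P'$ by small
affinoids, and let $\tau$ be the \v{C}ech complex of $\cG$. It is a complex of
$\frg'$-modules. By \ref{G} (ii) its cohomology groups are $N^i \otimes C$,
where $N^i = S^i(\Pi)^\la$ is admissible. By \ref{G} (iii) and the \v{C}ech
spectral sequence, each $N^i$ has a generic generalized infinitesimal
character as well.

For a complex $\sigma$ of $\frg'$-modules over $C$ with bounded cohomology we
define a quasi-coherent complex on $P'$ by
$$\Loc(\sigma)(U) = C_\bullet(\frn', \sigma \otimes_C \cO(U)) \,.$$
We use the dual $\cE^*$ of a quasi-coherent complex, which is a complex on the
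\'etale site of $P'$; see \ref{qc}.
\end{para}

\begin{lemma}\label{Gdual}
The cohomology sheaves of $\cG^*$ vanish outside degree $0$.
\end{lemma}

\Proof Fix a small $U$. For a Banach $\cO(U)$-algebra $B$ put
$$T(B) = \RHom_{\cO(U)}(\cG(U),B) \,.$$
If $U' \to U$ is \'etale and affinoid, then $\cG^*(U')$ is $T(\cO(U'))$,
twisted by $\omega$. If $B$ is an $R$-algebra, then \ref{G} (i) and
(\ref{dual}) give
$$T(B) \simeq C_\bullet(\frn, M \otimes B) \,.$$
Let $U'$ have a toric chart. By \ref{towers}, $T(\cO(U'))$ is a direct summand
of the value of $T$ on $\hO(\tU_\infty \times_U U'_\infty)$. So it has no
cohomology in positive degrees. It remains to find an \'etale covering of $U'$
on which its cohomology in negative degrees dies.

The space $W = \tU_\infty \times_U U'$ is a tower over $U'$, in the sense of
\ref{split}. It can also be described from the side of $\Omega$. Indeed, $\tU$
is the limit of the rigid spaces $\tU/K'$, which are \'etale over $\Omega$.
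The \'etale map $\tU \times_U U' \to \tU$ descends to one of them. Hence
$\tU \times_U U'$ is a tower over a quasi-compact rigid space $V_0$ which is
\'etale over $\Omega$, and $W$ is a tower over $\tU \times_U U'$.

Cover $V_0$ by finitely many affinoids $V$ as in Proposition \ref{exact}. The
preimage of $V$ in $W$ is quasi-compact and open. It is therefore the preimage
of an open subset of a finite layer $W_j$ of $W \to U'$, and we can take the
same $j$ for all $V$. Cover these subsets by affinoids $U''$ with toric
charts. The $U''$ form an \'etale covering of $U'$. For $U''$ belonging to $V$
put
$$Y_1 = W \times_{V_0} V_\infty \,, \qquad
Y_2 = Y_1 \times_{W_j} U''_\infty \,.$$
The space $Y_1$ is obtained from $V_\infty$ by finitely many towers, and $Y_2$
is obtained in the same way from $U''_\infty$. By \ref{towers} and
\ref{exact}, $T(\hO(Y_1))$ has no cohomology in negative degrees. By
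\ref{towers}, the map $T(\cO(U'')) \to T(\hO(Y_2))$ is injective on
cohomology. The map $T(\cO(U')) \to T(\hO(Y_2))$ factors through both
$T(\hO(Y_1))$ and $T(\cO(U''))$. So $T(\cO(U')) \to T(\cO(U''))$ is zero on
cohomology in negative degrees. \eop

\begin{lemma}\label{Locdual}
The cohomology sheaves of $\Loc(\tau)^*$ have no higher cohomology on $P'$.
\end{lemma}

\Proof Let $N$ be one of the $N^i$, and let $N^\vee$ be its dual. By
(\ref{dual}), and since $\omega = \Lambda^{n-1}\frn'$, we have
$$\Loc(N \otimes C)^* \simeq C^\bullet(\frn', N^\vee \otimes \cO) \otimes \omega
\simeq C_\bullet(\frn', N^\vee \otimes \cO)[1-n] \,.$$
By Proposition \ref{exact}, this time for $G'$, this is a single sheaf placed
in degree $n-1$. The bundle $\Lambda^k\frn'$ has cohomology only in degree
$k$, so the hypercohomology of the complex also sits in degree $n-1$. Hence
the sheaf has no higher cohomology. Filtering $\tau$ by its truncations, we
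see that the sheaves obtained from the various $N^i$ are the cohomology
sheaves of $\Loc(\tau)^*$. \eop

\noindent{\it Proof of Theorem \ref{main} (ii) and (iii).} For small $U$,
restriction and multiplication give a map from $\tau \otimes_C \cO(U)$ to the
\v{C}ech complex of $\cG$ for the induced covering of $U$. The latter is
quasi-isomorphic to $\cG(U)$, and $\frn'$ acts on it by zero. So the map
extends, by zero on the terms with $\Lambda^k\frn'$, $k>0$, to a morphism
$$\Loc(\tau) \lra \cG \,.$$
The composite $\tau \to \RG(P',\Loc(\tau)) \to \RG(P',\cG) = \tau$ is the
identity. By Serre duality (Lemma \ref{beilinson}) the map
\begin{equation}\label{inj}
H^j(P',\cG^*) \lra H^j(P',\Loc(\tau)^*)
\end{equation}
is therefore injective, and its source is $(N^{n-1-j})^\vee \otimes C$.

By \ref{Gdual} this source vanishes for $j<0$. The same lemma shows that
$\cG^* \to \Loc(\tau)^*$ factors through the truncation of $\Loc(\tau)^*$ in
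degrees $\le 0$. By \ref{Locdual} this truncation has no hypercohomology in
positive degrees. So (\ref{inj}) is zero for $j>0$, and its source vanishes
for $j > 0$ as well. Thus $N^i = 0$, and hence $S^i(\Pi) = 0$, for
$i \neq n-1$.

If $\Pi \neq 0$, then $S^{n-1}(\Pi) \neq 0$ by part (i), because generic
characters are regular. The infinitesimal character of a non-zero
finite-dimensional $\frg'$-module is never generic. So $S^{n-1}(\Pi)$ is
infinite-dimensional. This proves (ii).

The category in (iii) is stable under subobjects and quotients. The long exact
sequence and (ii) show that $S^{n-1}$ is exact on it and kills no non-zero
object. Such a functor is faithful. \eop

\subsection{Reduction modulo $p$}

\begin{cor}\label{modp}
Let $\Pi$ be as in \ref{scholze}, and let $\bar\pi$ be the reduction of
$\Pi^\circ$ modulo the maximal ideal of $\cO_L$.

(i) If $\delta$ is not locally nilpotent on $\pi$, then
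$H^i(P',\cF_{\bar\pi}) \neq 0$ for some $i$.

(ii) If $\Pi \neq 0$ and $\pi$ has a generic generalized infinitesimal
character, then $H^{n-1}(P',\cF_{\bar\pi})$ is infinite-dimensional.

(iii) Let $\bar\chi$ be any smooth character of the diagonal torus of
$GL_n(F)$ with values in a finite field of characteristic $p$. Let
$I(\bar\chi)$ be its smooth induction from a Borel subgroup. Then
$H^{n-1}(P',\cF_{I(\bar\chi)})$ is infinite-dimensional.
\end{cor}

\Proof Let $\varpi$ be a uniformizer of $L$. The complex
$S^\circ = R\varprojlim \RG(P',\cF_{\Pi^\circ/p^k})$ is derived
$\varpi$-complete, and its derived reduction modulo $\varpi$ is
$\RG(P',\cF_{\bar\pi})$. If the latter vanishes, so does $S^\circ$. This gives
(i). Moreover $H^{n-1}(S^\circ)/\varpi$ injects into
$H^{n-1}(P',\cF_{\bar\pi})$. If it were finite-dimensional, then
$H^{n-1}(S^\circ)$ would be finitely generated over $\cO_L$, contrary to
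\ref{main} (ii). This gives (ii).

For (iii) write $\bar\chi = (\bar\chi_1,\ldots,\bar\chi_n)$, and enlarge $L$
so that its residue field contains the values of $\bar\chi$. Let
$\log: F^\times \to F$ be a branch of the logarithm which vanishes on a
uniformizer. Choose $s_1,\ldots,s_n \in \bbZ_p$ which are sufficiently close
to $0$ and pairwise incongruent modulo $\bbZ$. Then
$$\chi_j(x) = [\bar\chi_j(x)] \cdot \exp(s_j \log x)$$
is a unitary character lifting $\bar\chi_j$; the brackets denote the
Teichm\"uller lift. The continuous induction of $(\chi_1,\ldots,\chi_n)$ is an
admissible unitary Banach representation with reduction $I(\bar\chi)$. Its
locally analytic vectors have infinitesimal character $(s_1,\ldots,s_n)$, up
to sign and the shift by half the sum of the positive roots. This character is
generic, so (ii) applies. \eop

For $n=2$, part (iii) excludes the first alternative in
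\cite[Thm. 1.7]{HM}, as was conjectured there.

\section{Appendix}

\subsection{Towers of finite \'etale coverings}

\begin{para}\label{split}
A {\it tower} is the limit of a sequence of finite \'etale surjections. We
call a homomorphism $A \to B$ of Banach algebras {\it split} if it has a
continuous $A$-linear retraction and if $B$ is a direct summand of an
orthonormalizable Banach $A$-module. Split homomorphisms are stable under
composition. The first condition makes every complex of $A$-modules a direct
summand of its base change to $B$. The second implies that
$- \widehat\otimes_A B$ preserves exact complexes of Banach $A$-modules.
\end{para}

\begin{lemma}\label{towers}
If $V$ has a toric chart, then $\cO(V) \to \hO(V_\infty)$ is split. If $Y'$ is
a tower over an affinoid perfectoid space $Y$, then $Y'$ is affinoid
perfectoid and $\hO(Y) \to \hO(Y')$ is split.
\end{lemma}

\Proof The monomials $T^a$ with $a \in (\bbZ[1/p] \cap [0,1))^{n-1}$ form a
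Banach basis of $\hO(V_\infty)$ over $\cO(V)$; cf.
\cite[Lemma 4.5]{Sch1}. This proves the first assertion.

For the second let $A = A_0 \to A_1 \to \ldots$ be the rings of the layers.
By almost purity they are perfectoid, and $A_{j+1}^\circ$ is almost finite
\'etale and almost faithfully flat over $A_j^\circ$. So there are $A_j$-linear
retractions $r_j: A_{j+1} \to A_j$ of norm at most $1+2^{-j}$. Also, each
$A_j$ is a direct summand of a finite free $A$-module by means of maps of norm
at most $2$. The composites of the $r_j$ are uniformly bounded. They identify
$\hO(Y')$ with the completed direct sum of $A$ and the kernels of the $r_j$.
These kernels are direct summands of finite free $A$-modules, with uniform
bounds. \eop

\subsection{Quasi-coherent complexes on projective space}

\begin{para}\label{qc}
A {\it quasi-coherent complex} $\cE$ on $P'$ assigns to each small affinoid
$U$, functorially, a complex $\cE(U)$ of solid $\cO(U)$-modules with bounded
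cohomology, in such a way that
$$\cE(U) \otimes^{\bf L}_{\cO(U)} \cO(U') \simeq \cE(U')
\qquad \mbox{for } U' \subset U \,.$$
By Tate's acyclicity theorem $\cE$ satisfies descent for finite coverings.
Thus $\RG(P',\cE)$ is computed by the \v{C}ech complex of any finite small
covering. For an affinoid $U'$ which is \'etale over a small $U$ put
$$\cE^*(U') = \RHom_{\cO(U)}(\cE(U),\omega(U')) \,.$$
This is a complex of abstract vector spaces, bounded below and independent of
$U$. It satisfies \'etale descent because $\omega$ does. So $\cE^*$ is a
complex on the \'etale site of $P'$ whose cohomology on $U'$ is computed by
$\cE^*(U')$.
\end{para}

\begin{lemma}\label{beilinson}
A quasi-coherent complex $\cE$ has a finite filtration with graded pieces
$$\RG(P',\cE \otimes \Lambda^kQ^\vee) \otimes_C \cO(-k)[k] \,,
\qquad 0 \le k \le n-1 \,.$$
The trace on $H^{n-1}(P',\omega)$ induces a quasi-isomorphism
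$$\RG(P',\cE^*)[n-1] \simeq \RHom_C(\RG(P',\cE),C) \,.$$
\end{lemma}

\Proof The structure sheaf of the diagonal in $P' \times P'$ has a Koszul
resolution by the bundles $\cO(-k) \boxtimes \Lambda^kQ^\vee$ \cite{Bei}. Let
$U_I$ be an intersection of members of a finite small covering, and let $U$ be
small. On $U \times U_I$ we obtain a resolution of $\cO(U \cap U_I)$ by the
Banach modules $\cO(-k)(U) \otimes_C (\Lambda^kQ^\vee)(U_I)$. Take the derived
tensor product with $\cE(U_I)$ over $\cO(U_I)$. This gives a filtration of
$\cE(U \cap U_I)$ with graded pieces
$$\cO(-k)(U) \otimes_C (\cE \otimes \Lambda^kQ^\vee)(U_I)[k] \,.$$
Passing to the \v{C}ech complex in $I$ proves the first assertion. It reduces
the second to the case $\cE = H \otimes_C \cO(-k)$ with a complex $H$ of solid
vector spaces. There it follows by applying $\RHom_C(H,-)$ to Serre duality
for $\cO(-k)$. \eop

\subsection{Exactness of localization}

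\begin{para}\label{coadmissible}
Let $H$ be a compact open subgroup of $G$ or of $G'$. We write $P$, $\frg$ and
$\frn$ for the corresponding objects in both cases. Let $N$ be an admissible
locally analytic representation of $H$, with dual $M$. Choose a Lie lattice
$\frh$ in $\Lie(H) \otimes_{\Qp} L$, and let $A_m^\circ$ be the $p$-adic
completion of $U(p^m\frh)$. The distribution algebra of $H$ is Fr\'echet--Stein
with respect to algebras which are finite free over $A_m = A_m^\circ[1/p]$
(\cite{ST}, \cite[\S 6.5]{Ar}). Hence $M = \varprojlim M_m$ with finitely
generated $A_m$-modules $M_m$ and with transition maps of dense image.

For a Banach space $B$ one has
\begin{equation}\label{dual}
\RHom_L(N,B) = \varprojlim_m M_m \widehat\otimes B = M \otimes B \,,
\end{equation}
concentrated in degree zero. Indeed, $N$ is a countable colimit of Smith
spaces, which are projective in the category of solid vector spaces
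\cite{RR1}. The higher limit vanishes by the topological Mittag-Leffler lemma.
\end{para}

\begin{prop}\label{exact}
Suppose that $N$ has a generic generalized infinitesimal character. Every
quasi-compact rigid space $V_0$ over $C$ which is \'etale over $P$ has a
finite covering by open affinoids $V$ with toric charts and with the following
property. For every split homomorphism $\cO(V) \to B$, the complex
$C_\bullet(\frn, M \otimes B)$ has homology only in degree zero.
\end{prop}

\Proof We may assume that $V_0$ is an affinoid with a toric chart. After
enlarging $L$ we may assume that $V_0 \to P$ is defined over $L$, and that $L$
contains the entries of the infinitesimal character. By the flattening theorem
\cite{BL}, this map has a flat formal model ${\mathfrak V} \to \frX$, where
$\frX$ is an admissible blow-up of the formal projective space over $\cO_L$.
Cover ${\mathfrak V}$ by affine opens ${\rm Spf}\, B_0^\circ$ whose generic
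fibres are rational in $V_0$ and which map to affine opens
${\rm Spf}\, A^\circ$ of $\frX$. These generic fibres, extended to $C$, will
be the affinoids $V$.\\

{\it Step 1: coherent modules.} For large $m$ the lattice $p^m\frh$ acts on
$\cO_\frX$ by derivations which are divisible by $p$. Then
$\cA = \cO_\frX \widehat\otimes A_m^\circ$ is a $p$-adically complete sheaf of
rings with
$$\cA/p \simeq \cO_\frX/p \otimes_{\cO_L/p} {\rm Sym}(\frh/p) \,.$$
Its rings of sections on affine opens are noetherian. By
\cite[\S\S 3.3--3.4]{Ber}, coherent $\cA[1/p]$-modules have coherent lattices,
and on affine opens they correspond to finitely generated modules.

Let $\cH$ be such a module, with a $p$-torsion-free lattice $\cH^\circ$. The
projective formal scheme $\frX$ has an ample line bundle $\mathcal L$ with
generic fibre $\cO(d)$ for some $d>0$. The reduction $\cH^\circ/p$ is a
coherent sheaf on a projective scheme over ${\rm Sym}(\frh/p)$. By Serre's
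theorem, $\cH^\circ/p \otimes \mathcal L^k$ is generated by its sections and
has no higher cohomology for large $k$. By completeness we conclude that, for
large $k$,
\begin{equation}\label{serre}
H^{>0}(\frX,\cH(dk)) = 0 \,, \qquad \mbox{and} \quad
H^0(\frX,\cH(dk)) \neq 0 \mbox{ if } \cH \neq 0 \,.
\end{equation}

{\it Step 2: translation.} Suppose in addition that $\cH$ is a $\cD$-module on
which $Z(\frl)$ has a generalized character $\mu$, with entries pairwise
incongruent modulo $\bbZ$. Then $\cH(k)$ has the generalized character
$\mu - ke_1$, whose entries are again pairwise incongruent. Consider the
sequences
$$0 \to \cH \to \cH(1) \otimes \cO^n \to \cH(1) \otimes Q \to 0 \,,$$
$$0 \to \cH(-1) \otimes Q^\vee \to \cH(-1) \otimes (\cO^n)^\vee \to \cH \to 0 \,.$$
By (\ref{kostant}), the generalized characters of $Z$ on $\cH(1) \otimes Q$
and $\cH(-1) \otimes Q^\vee$ are among the $\mu \pm (e_j - e_1)$ with
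$j \neq 1$. None of these is a permutation of $\mu$. So both sequences split
as sequences of sheaves of $Z$-modules.

By iteration, $\cH$ is a direct summand of a finite sum of copies of $\cH(k)$,
and $\cH(k)$ is a direct summand of a finite sum of copies of $\cH$. Together
with (\ref{serre}) this shows that $\cH$ has no higher cohomology, and that
$H^0(\frX,\cH) = 0$ implies $\cH = 0$.\\

{\it Step 3: exactness on $\frX$.} The sheaf
$\cO_\frX \widehat\otimes M_m = \cA[1/p] \otimes_{A_m} M_m$ is coherent. For
large $m$, the lattice $p^m\frh$ acts trivially modulo $p$ on the pull-back of
the standard integral model of $\frn$. Hence
$C_\bullet(\frn,\cO_\frX \widehat\otimes M_m)$, with the diagonal action, is a
complex of coherent $\cA[1/p]$-modules.

Its homology sheaves $\cH_k$ are $\cD$-modules, because a Lie algebra acts
trivially on its homology. By the lemma of Casselman and Osborne \cite{CO},
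applied over the rings of sections of $\cO_\frX$, the subring
$Z \subset Z(\frl)$ acts on $\cH_k$ through its action on $M_m$. So $\cH_k$ is
a finite direct sum of modules as in Step 2. In particular $H^0(\frX,\cH_k)$
is the hypercohomology of the complex in degree $-k$.

On the other hand, the term $\Lambda^k\frn \widehat\otimes M_m$ in degree $-k$
has cohomology only in degree $k$. So the hypercohomology is concentrated in
degree zero. By Step 2 we get $\cH_k = 0$ for $k>0$.\\

{\it Step 4: base change.} Put $A = A^\circ[1/p]$. Submodules of finitely
generated modules over a noetherian Banach algebra are closed. So by Step 3,
$C_\bullet(\frn, M_m \widehat\otimes A)$ is a resolution of a Banach
$A$-module. The augmented complex has a lattice consisting of complete
$A^\circ$-modules, whose homology is killed by a power of $p$ by the open
mapping theorem. This property survives the completed tensor product with the
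flat $A^\circ$-algebra $B_0^\circ$: it holds with a uniform exponent modulo
every power of $p$, and hence in the limit. The augmented complex therefore
stays exact after base change to $B_0^\circ[1/p]$. It stays exact after
further base change to $C$ and then to $B$.

Thus for all large $m$ the complex $C_\bullet(\frn, M_m \widehat\otimes B)$ is
a resolution of a Banach space. The transition maps have dense image on the
terms of these complexes, and therefore also on the spaces they resolve. By
the topological Mittag-Leffler lemma the limit $C_\bullet(\frn,M \otimes B)$
has homology only in degree zero. \eop

\end{document}
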